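\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{plain}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cW}{\mathcal W}
\newcommand{\cR}{\mathcal R}
\newcommand{\sym}[1]{\langle #1\rangle}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Cal}{Cal}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\vol}{vol}

\title{Simplicity of groups of Hamiltonian $C^1$-diffeomorphisms}
\author{Claude}
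\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the group of Hamiltonian $C^1$-diffeomorphisms of a closed connected symplectic manifold is simple. We also prove that the kernel of the Calabi homomorphism is simple for compactly supported symplectic $C^1$-diffeomorphisms of a ball. Both results cover area-preserving maps in dimension two, where the corresponding groups of homeomorphisms are known not to be simple.

\medskip
\noindent\emph{Mathematics Subject Classification}: Primary 57S05; Secondary 53D05, 58D05, 37E30.

\noindent\emph{Keywords}: Hamiltonian diffeomorphism, simple group, Calabi homomorphism, finite regularity, spectral gap.
\end{abstract}

\section{Introduction}

The identity component of the group of compactly supported smooth diffeomorphisms of a connected manifold is simple (see \cite{Ep}, \cite{Th}). Mather \cite{Ma2} extended this to diffeomorphisms of class $C^r$, provided that $r$ differs from the dimension plus one. In the symplectic category, Banyaga \cite{Ba} proved that the smooth Hamiltonian diffeomorphisms of a closed connected manifold form a simple group, and that on an open connected manifold the kernel of the Calabi homomorphism is simple. A quantitative refinement is due to Edtmair \cite{Ed}. At the other end of the scale, the group of Hamiltonian homeomorphisms of a compact surface is not simple (see \cite{CHS}, \cite{CHMSS}).

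This raises the question of what happens in finite regularity. Mather's method uses maps that compress volume, so it does not apply. We know of no earlier result which decides the case $r=1$ in any dimension, and we settle this case here.

To state the results, let $M$ be a closed connected symplectic manifold and $\Symp^1(M)$ its group of symplectic $C^1$-diffeomorphisms, with the $C^1$-topology. The flux of a continuous path $(f_t)$ starting at the identity is defined as in the smooth case: it assigns to a loop $\gamma$ the symplectic area of the cylinder swept out by $f_t\circ\gamma$. We let $\Ham^1(M)$ be the group of endpoints of paths with zero flux. We show (see Section~\ref{sec:global})

\begin{thmA}
For each closed connected symplectic manifold $M$, the group $\Ham^1(M)$ is simple.
\end{thmA}

Now let $U$ be an open ball in $\R^{2n}$, or all of $\R^{2n}$. We write $\cG(U)$ for the group of symplectic $C^1$-diffeomorphisms which are joined to the identity by a continuous path of such maps, supported in a fixed compact subset of $U$. If $\lambda$ is a primitive of the symplectic form and $f\in\cG(U)$, then $f^*\lambda-\lambda=d\varphi_f$ for a unique $\varphi_f\in C^1_c(U)$. The formula $\Cal(f):=\int\varphi_f$ defines the Calabi homomorphism, up to normalization.

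\begin{thmB}
The kernel of $\Cal\colon\cG(U)\to\R$ is simple. In particular, it is the commutator subgroup of $\cG(U)$.
\end{thmB}

Both theorems follow from a reduction of the norm (Proposition~\ref{prop:reduce}). Modulo a smooth map and a bounded number of commutators, the $C^1$-distance of a map from the identity can be halved. A difficulty specific to $r=1$ is that no good roots are available. Scaling a $C^2$ generating function gives a path which is continuous in the $C^1$-topology, but need not be Lipschitz.

We construct approximate roots which are exact outside a set of small measure (Section~\ref{sec:factor}). What remains on this set is cut into small pieces, and the construction is repeated on each piece. The cutting is arranged so that the norms do not grow during the repetition. Finally, a spectral gap for rotations allows us to move the pieces into smaller and smaller balls, using a number of conjugations that does not depend on their sizes (Section~\ref{sec:conc}).

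Several tools are borrowed. Infinite repetition along disjoint balls goes back to Mather \cite{Ma1}, and the use of slowly moving conjugators in class $C^1$ is in the spirit of Tsuboi \cite{Ts}. Lemma~\ref{lem:reg} combines Whitney's construction (see \cite[Chapter VI]{St}) with the truncation method of \cite{Li} and \cite{AF}. Shifted systems of cubes are a standard device in harmonic analysis (cf.\ \cite{Me}). The reservation procedure in Lemma~\ref{lem:route} adapts an idea from on-line routing in expanders (cf.\ \cite{FFP}). Spectral gaps have been used to rearrange measurable sets in \cite{GMP}.

\section{Preliminaries and notation}

\subsection{Notation}

Let $d:=2n$, let $J$ be the standard symplectic matrix, and let $B$ be the open unit ball of $\R^d$. The letter $C$ denotes constants that depend only on $d$, unless we say otherwise. For a compactly supported symplectic $C^1$-diffeomorphism $f$ of $\R^d$ we define the \emph{norm}
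\[
\|f\|:=\sup_x|Df(x)-I|.
\]
We let $\cS(W,\lambda)$ be the set of such maps with support in $W$ and $\|f\|\le\lambda$. We call $f$ \emph{small} if $\|f\|$ is below a suitable constant depending on $d$. Conjugation by $x\mapsto rx+v$ preserves symplectic maps and their norms, so all statements below may be rescaled.

We use three elementary facts without mention. First, $1+\|fg\|\le(1+\|f\|)(1+\|g\|)$. Second, if $f$ fixes a set $E$ pointwise, then $|f(x)-x|\le\|f\|\dist(x,E)$. Third, let maps $f_j$ be the identity outside pairwise disjoint open sets with bounded union, and let $\|f_j\|\to0$. Then they commute, $\prod_jf_j$ converges in $C^1$, and its norm is $\sup_j\|f_j\|$.

\subsection{Generating functions}

For $S\in C^2_c(\R^d)$ with small Hessian, the equations
\[
f_S(x)=x+J\nabla S(y),\qquad y=\tfrac12\bigl(x+f_S(x)\bigr)=:\mu_S(x)
\]
define a symplectic $C^1$-diffeomorphism $f_S$, and
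\begin{equation}\label{eq:cayley}
Df_S(x)=\bigl(I-\tfrac12A\bigr)^{-1}\bigl(I+\tfrac12A\bigr)\quad\text{with }A=JD^2S(\mu_S(x)).
\end{equation}
Every small $f$ arises in this way, since $(f-\id)\circ\bigl(\frac{\id+f}2\bigr)^{-1}$ is a Hamiltonian vector field of class $C^1$. The numbers $\|f_S\|$ and $\|D^2S\|_\infty$ are comparable, and $\mu_S$ is bi-Lipschitz with constant close to $1$. If $\nabla S=\nabla S'$ at $\mu_S(x)$, then $f_S(x)=f_{S'}(x)$. The path $t\mapsto f_{tS}$ shows that small maps supported in a ball $U$ belong to $\cG(U)$.

\subsection{Regularization on open sets}

We need $d+1$ systems of cubes. Let $q:=d+2$. For $0\le i\le d$ and $k\in\mathbb Z$, let $\Sigma_i(k)$ be the union of the hyperplanes
\[
\bigl\{x: x_l\in q^{-k}\bigl(\mathbb Z+\tfrac{i}{d+1}\bigr)\bigr\},\qquad l=1,\dots,d.
\]
Let $\cD_i(k)$ be the set of closed cubes of side $q^{-k}$ that they cut out. We call $k$ the \emph{generation} of these cubes. Since $q\equiv1 \pmod{d+1}$, we have $\Sigma_i(k)\subseteq\Sigma_i(k+1)$. There are more systems than coordinates, so
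\begin{equation}\label{eq:grids}
\max_{0\le i\le d}\dist(x,\Sigma_i(k))\ge\frac{q^{-k}}{2(d+1)}\quad\text{for all }x.
\end{equation}

For a bounded open set $\Omega$, let $\cW_i(\Omega)$ consist of the maximal cubes $Q$ of the $i$-th system whose side is at most $c\dist(Q,\Omega^c)$. They cover $\Omega$, have disjoint interiors, and have side comparable to $\dist(Q,\Omega^c)$. We fix $c=c(d)$ so small that the following holds, where $K=K(d)$ is the constant of Proposition~\ref{prop:conc} (which does not use these cubes).
\begin{itemize}
\item Intersecting cubes from any of the $\cW_i(\Omega)$ differ in generation by at most $1$.
\item The cubes enlarged by the factor $10^3dK$ lie in $\Omega$. Each $\cW_i(\Omega)$ splits into $C$ classes, called \emph{colours}, within which the enlarged cubes are disjoint.
\end{itemize}
We write $M$ for the uncentred maximal operator in this subsection and in Section~\ref{sec:factor}.

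\begin{lem}\label{lem:reg}
Let $S\in C^2_c(\R^d)$ and let $\Omega$ be bounded and open. There are functions $T_Q\in C^2$ supported in $2Q$, for $Q\in\cW_0(\Omega)$, with the following properties.
\begin{enumerate}
\item[(a)] $\|D^2T_Q\|_\infty\le C\osc(D^2S;2Q)$. Hence all subseries of $\sum T_Q$ converge in $C^2$.
\item[(b)] $S^\Omega:=S-\sum T_Q$ is smooth on $\Omega$. For $y\in\Omega$, $\delta:=\dist(y,\Omega^c)$ and each symmetric matrix $A$,
\[
|D^2S^\Omega(y)-A|+\delta|D^3S^\Omega(y)|\le\frac{C}{\delta^d}\int_{B(y,\delta/2)}|D^2S-A|.
\]
\item[(c)] If $\Omega=\{M|D^2S|>\lambda\}$, then $\|D^2S^\Omega\|_\infty\le C\lambda$ and $|\Omega|\le C\lambda^{-2}\|D^2S\|_{L^2}^2$. If moreover $C\|D^2S\|_{L^1}\le\lambda$, then $\Omega$ lies within distance $\frac12$ of the support of $S$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $(\varphi_Q)$ be a Whitney partition of unity on $\Omega$ subordinate to the cubes $2Q$. Let $P_Q$ be the quadratic polynomial for which $S-P_Q$ and its derivatives of order at most two have mean zero on $2Q$. We set $T_Q:=\varphi_Q(S-P_Q)$. Then (a) follows by integration and the uniform continuity of $D^2S$.

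On $\Omega$ we have $S^\Omega=\sum\varphi_QP_Q$. Denote the right hand side in (b) by $a$, and let $y\in2Q\cap2Q'$. The Poincar\'e inequality and the equivalence of norms on polynomials give $|D^2P_Q-A|\le Ca$ and $|D^j(P_Q-P_{Q'})(y)|\le Ca\delta^{2-j}$. This proves (b).

For (c), take $A=0$ and note that $B(y,2\delta)$ meets $\Omega^c$, where $M|D^2S|\le\lambda$. The statements about $\Omega$ follow from the maximal theorem and the definition of $M$.
\end{proof}

For a small map $F=f_S$ and a bounded open set $U$, let $F^U$ be the map generated by $S^{\mu_S(U)}$.

\begin{cor}\label{cor:reg}
The map $F^U$ coincides with $F$ outside $U$, is smooth on $U$, and satisfies $\|F^U\|\le C\|F\|$. For $x\in U$ and $\delta:=\dist(x,U^c)$,
\begin{equation}\label{eq:reg}
|DF^U(x)-DF(x)|+\delta|D^2F^U(x)|\le C\osc\bigl(DF;B(x,\tfrac23\delta)\bigr).
\end{equation}
\end{cor}

\begin{proof}
The midpoint maps of $F$ and $F^U$ agree outside $U$. Hence their values at $x$ differ by at most $C\|F\|\delta$. Now use \eqref{eq:cayley} and Lemma~\ref{lem:reg}(b) with $A=D^2S(\mu_S(x))$.
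\end{proof}

For a closed cube $Q$ we write $F^Q:=F^{\operatorname{int}Q}$ and define
\begin{equation}\label{eq:piece}
F_Q:=(F^Q)^{-1}F.
\end{equation}
This map is supported in $Q$, and $\|F_Q\|\le C\osc(DF;Q)$ by \eqref{eq:reg}.

\section{Relations of bounded cost}

We shall perform infinitely many calculations modulo commutators at the same time. For this we need to keep track of their lengths.

\begin{defi}
Let $W\subseteq\R^d$ be open, $\eps>0$ and $m\in\mathbb N$. In the free abelian group with one generator $\sym f$ for each map $f$, the \emph{elementary relations} are the following elements.
\begin{enumerate}
\item[(R1)] $\sym{fg}-\sym f-\sym g$, where $f,g,fg\in\cS(W,m\eps)$.
\item[(R2)] $\sym{\phi^1b\phi^{-1}}-\sym b$, where $\phi^t$ is the flow of a Hamiltonian $H\in C^\infty_c(W)$ with $\|D^2H\|_\infty\le m$, and $\phi^tb\phi^{-t}\in\cS(W,m\eps)$ for all $t\in[0,1]$.
\end{enumerate}
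Let $x$ and $y$ be sums of at most $m$ generators from $\cS(W,m\eps)$. We write $x\approx y$, \emph{in $W$, at size $\eps$ and with cost $m$}, if $x-y$ is a signed sum of at most $m$ elementary relations. For maps, $f\approx g$ means $\sym f\approx\sym g$.
\end{defi}

These notions are invariant under rescaling. Relations can be added and composed, and the resulting cost is bounded in terms of the given ones.

\begin{lem}\label{lem:conj}
Let $b\in\cS(B,\eps)$ be small and $\Lambda\ge1$. The following relations hold at size $\eps$, with a cost depending only on $d$ and $\Lambda$.
\begin{enumerate}
\item[(a)] If $\tau$ is the translation by a vector $v$ with $|v|\le\Lambda$, then $\tau b\tau^{-1}\approx b$ in the $2$-neighbourhood of the segment $[0,v]$.
\item[(b)] If $\sigma$ is a smooth symplectomorphism supported in $B$ such that $\sigma^{\pm1}$ have first and second derivatives bounded by $\Lambda$, then $\sigma b\sigma^{-1}\approx b$ in $5B$.
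\end{enumerate}
\end{lem}

\begin{proof}
(a) Cut off a linear Hamiltonian.

(b) Let $H$ and $\tau^t$ be the Hamiltonian and the flow from (a) for $v=3e_1$. The map $b':=\tau^1b\tau^{-1}$ commutes with $\sigma$. The flow $\phi^t:=\sigma\tau^{-t}\sigma^{-1}$ has the Hamiltonian $-H\circ\sigma^{-1}$, whose Hessian is bounded in terms of $\Lambda$. Further, $\phi^tb'\phi^{-t}=\sigma\tau^{1-t}b\tau^{t-1}\sigma^{-1}$ has norm at most $C(\Lambda)\eps$, and it equals $\sigma b\sigma^{-1}$ for $t=1$.
\end{proof}

\begin{lem}\label{lem:parallel}
Let $W_j$ be pairwise disjoint open sets. Assume that $\sum_l\sym{f_{j,l}}\approx\sum_l\sym{g_{j,l}}$ in $W_j$, at size $\eps_j$ and with cost $m$. Put $f_l:=\prod_jf_{j,l}$ and $g_l:=\prod_jg_{j,l}$.
\begin{enumerate}
\item[(a)] If there are finitely many $j$ and all $\eps_j=\eps$, then $\sum_l\sym{f_l}\approx\sum_l\sym{g_l}$ in $\bigcup W_j$ at size $\eps$, with a cost depending only on $m$.
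\item[(b)] If $\eps_j\to0$ and $\bigcup W_j$ is relatively compact in a ball $U$, then $\prod_lf_l$ and $\prod_lg_l$ have the same class in the abelianization of $\cG(U)$. Here we assume that the $m\eps_j$ are small.
\end{enumerate}
\end{lem}

\begin{proof}
For each $j$, list the maps occurring in the relation. Record the types and signs of the elementary relations, and which of the listed maps are equal. The number of possible records is bounded in terms of $m$. Splitting the index set, we may assume that the record does not depend on $j$. We then multiply corresponding maps over $j$. This preserves (R1). In case (a) it also preserves (R2), because the Hamiltonians can be added.

In case (b), it remains to show that $\prod_j\phi_j^1b_j\phi_j^{-1}$ and $\prod_jb_j$ have the same class. Let $k_j:=\lceil\eps_j^{-1/2}\rceil$, $h_j:=\phi_j^{1/k_j}$ and
\[
\beta_j:=b_j\,(h_jb_jh_j^{-1})\cdots(h_j^{k_j-1}b_jh_j^{1-k_j}).
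\]
Then $\|h_j\|\le e^{m/k_j}-1\to0$ and $\|\beta_j\|\le(1+m\eps_j)^{k_j}-1\to0$. Hence $\prod h_j$ and $\prod\beta_j$ belong to $\cG(U)$. The assertion follows by multiplying the identities $h_j\beta_jh_j^{-1}=b_j^{-1}\beta_j\,\phi_j^1b_j\phi_j^{-1}$ over $j$.
\end{proof}

\section{Concentration of small pieces}\label{sec:conc}

We show that maps supported in disjoint balls of small total volume can be moved into a prescribed ball. The cost will depend neither on the number of the balls nor on their radii.

\subsection{A routing lemma}

Let $X:=(S^2)^n$, with the product metric, the product symplectic form and the normalized volume. We use the following consequence of the theorem of Drinfeld \cite{Dr} (see also \cite{LPS}). For each $\zeta>0$ there is a finite family $\cR$ in $SO(3)^n$, repetitions allowed, such that the operator
\[
Pu:=|\cR|^{-1}\sum_{a\in\cR}u\circ a
\]
has norm at most $\zeta$ on the functions of mean zero in $L^2(X)$.

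Let $I:=\cR^3$, and let $\nu$ be the product probability measure on $I\times X$. We call the sets $\{i\}\times X$ \emph{layers}; a ball in $I\times X$ is a ball in one layer. For $i=(a_1,a_2,a_3)$ and $j\in\{1,2,3\}$ we set $\pi_j(i,x):=a_jx$.

\begin{lem}\label{lem:route}
For each $\kappa>0$ there are $\cR$, with $|I|\ge1/\kappa$, and $v>0$ with the following property. Given finitely many disjoint balls $B_\alpha\subseteq I\times X$ of total measure at most $v$, one can choose $j_\alpha\in\{1,2,3\}$ such that each point of $X$ lies in at most $2\kappa|I|$ of the balls $\pi_{j_\alpha}(B_\alpha)$.
\end{lem}

\begin{proof}
For $W\subseteq I\times X$ and $H\subseteq X$ we define
\begin{align*}
w_W(y)&:=|I|^{-1}\,\#\{(i,j):(i,a_j^{-1}y)\in W\},\qquad H(W):=\{w_W>\kappa\},\\
D(H)&:=\{p:\pi_j(p)\in H\text{ for at least two }j\}.
\end{align*}
Then $\vol H(W)\le3\nu(W)/\kappa$. Since the three rotations are independent,
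\[
\nu(D(H))\le3\|P1_H\|_{L^2}^2\le3\vol(H)\,\bigl(\vol(H)+\zeta^2\bigr).
\]
A \emph{marked set} $E$ is a set of points $p\in I\times X$, each with a radius $r(p)$. We write $tE$ for the union of the balls $B(p,t\,r(p))$. The covering lemma gives $\nu(3E)\le C\nu(1E)$. Hence we can choose $\zeta$ and $v_0$ such that
\begin{equation}\label{eq:half}
\nu\bigl(D(H(3E))\bigr)\le\tfrac12\nu(1E)\quad\text{whenever }\nu(1E)\le v_0.
\end{equation}
Let all radii of $E$ be at least $r$. We call a point $p$ \emph{$r$-endangered by $E$} if $B(\pi_jp,r)$ meets $H(1E)$ for at least two $j$. In this case
\begin{equation}\label{eq:danger}
B(p,r)\subseteq D(H(3E)),
\end{equation}
because $w_{3E}(y')\ge w_{1E}(y)$ whenever $\dist(y,y')<2r$.

\emph{Reservation.} Let $r_k:=2^{-k}$, where $k$ runs through a finite interval that covers all radii of the $B_\alpha$. We construct increasing marked sets $E_k$, starting from the empty set. Given $E_{k-1}$, we first add the centres of the $B_\alpha$ with radius in $(r_k/2,r_k]$. Then we repeatedly add all points that are $r_k$-endangered by the current set, and let $E_k$ be the union. New points get the radius $r_k$, and old points keep their radius. Every point that is $r_k$-endangered by $E_k$ belongs to $E_k$, as it is already endangered at a finite stage.

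If a stage $E$ has $\nu(1E)\le v_0$, then by \eqref{eq:danger} the next stage $E'$ satisfies $1E'\subseteq\bigcup2B_\alpha\cup D(H(3E))$. By \eqref{eq:half}, $\nu(1E')\le Cv+v_0/2$. So for small $v$ all stages have measure at most $v_0$.

\emph{Choice.} Let $F_{k,0}:=E_k\setminus E_{k-1}$, and let $F_{k,t+1}$ consist of the points of $F_{k,t}$ which are $r_k$-endangered by $F_{k,t}$. By \eqref{eq:half} and \eqref{eq:danger}, $\nu(1F_{k,t})$ is halved at each step. Since all radii equal $r_k$, the set $F_{k,t}$ is empty for large $t$.

Let $p\in F_{k,t}\setminus F_{k,t+1}$. For at least two $j$, the ball $B(\pi_jp,r_k)$ misses $H(1F_{k,t})$. For at least two $j$ it misses $H(1E_{k-1})$, because $p\notin E_{k-1}$. We choose $j(p)$ with both properties, and set $j_\alpha:=j(p_\alpha)$ for the centre $p_\alpha$ of $B_\alpha$.

\emph{Counting.} Let $y\in X$, and consider the $\alpha$ with $y\in\pi_{j_\alpha}(B_\alpha)$. Among the indices $(k,t)$ of their centres, take the largest $k$, and for this $k$ the smallest $t$. Then $y\notin H(1E_{k-1})$ and $y\notin H(1F_{k,t})$. All balls under consideration lie in $1E_{k-1}$ or in $1F_{k,t}$. By disjointness, they give different pairs $(i,j)$. So there are at most $2\kappa|I|$ of them.
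\end{proof}

\subsection{Moving the pieces}

\begin{prop}\label{prop:conc}
There is $K=K(d)$ such that for each $\rho>0$ there are $\eta>0$, $R$ and $m$ with the following property. Let $B_\alpha=B(x_\alpha,r_\alpha)$ be finitely many balls such that the $KB_\alpha:=B(x_\alpha,Kr_\alpha)$ are disjoint, lie in $B$ and have total volume at most $\eta$. Then there are translations $\tau_\alpha$ for which the balls $\tau_\alpha(B_\alpha)$ are disjoint and lie in $\rho B$, and
\[
\prod_\alpha p_\alpha\approx\prod_\alpha\tau_\alpha p_\alpha\tau_\alpha^{-1}\quad\text{in }RB,\text{ at size $\eps$ and with cost }m,
\]
for all small $p_\alpha\in\cS(B_\alpha,\eps)$.
\end{prop}

\begin{proof}
Let $\kappa$ be small, and take $I$ from Lemma~\ref{lem:route}. Put $l:=C|I|^{-1/d}$, so that $B$ is covered by $|I|$ balls of radius $l$, which we call cells. Rescale $X$ so that there is an atlas of $C$ symplectic embeddings $B(0,3l)\to X$, each $\Lambda$-bi-Lipschitz, for which the images of $B(0,l)$ cover $X$. Here $\Lambda$ depends only on $d$.

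We assign each $\alpha$ to a cell containing $x_\alpha$, and map the doubled $i$-th cell into the $i$-th layer by a translation and a chart. For small $\eta$, the images of the $KB_\alpha$ contain disjoint balls of radius $Kr_\alpha/\Lambda$ with total measure at most $v$. Lemma~\ref{lem:route} sends these to balls in $X$ with overlap at most $2\kappa|I|$.

Shrink these balls by the factor $3$. If a shrunken ball meets one that is at least as large, then its centre lies in the unshrunken version of the latter. Greedy colouring in order of decreasing radius therefore splits the shrunken balls into at most $3\kappa|I|$ disjoint families. For each pair consisting of a family and a chart, we reserve its own ball of radius $3l$ in $\R^d$. The total volume of these is at most $C\kappa$. For small $\kappa$ they can thus be placed disjointly in $\rho B$.

Composing the maps, we obtain for each $\alpha$ a $\Lambda^2$-bi-Lipschitz symplectic embedding $\psi_\alpha$ of $KB_\alpha$. The balls
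\[
B'_\alpha:=B\bigl(\psi_\alpha(x_\alpha),Kr_\alpha/(3\Lambda^2)\bigr)
\]
are disjoint and lie in $\rho B$. Cover the cells by finitely many balls which are so small that each rotation from $\cR$ takes their doubles into a single chart. For small $\eta$, we can then arrange that each $\psi_\alpha$ is the restriction of a member of a fixed finite list of smooth symplectic embeddings of closed balls. These extend to compactly supported smooth symplectomorphisms of $\R^d$ (see \cite{MS}). We group the indices according to this list and apply Lemma~\ref{lem:conj}(b). This gives $\prod p_\alpha\approx\prod\psi_\alpha p_\alpha\psi_\alpha^{-1}$, with a cost depending only on $\rho$.

Let $\tau_\alpha$ be the translation taking $x_\alpha$ to $\psi_\alpha(x_\alpha)$. Rescale $\tau_\alpha(B_\alpha)$ to $B$. For small $\eta$, the map $\psi_\alpha\tau_\alpha^{-1}$ is then $C^3$-close on $2B$ to a linear symplectic map $A$ with $|A^{\pm1}|\le\Lambda^2$. We cut off the generating function of $A^{-1}\psi_\alpha\tau_\alpha^{-1}$, and the two quadratic Hamiltonians given by the polar decomposition of $A$. This yields a smooth symplectomorphism $\sigma_\alpha$, supported in $4\Lambda^2B$ and equal to $\psi_\alpha\tau_\alpha^{-1}$ on $B$, such that $\sigma_\alpha^{\pm1}$ have uniformly bounded first and second derivatives.

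For $K:=60\Lambda^4$, Lemma~\ref{lem:conj}(b) gives $\psi_\alpha p_\alpha\psi_\alpha^{-1}\approx\tau_\alpha p_\alpha\tau_\alpha^{-1}$ in $B'_\alpha$. An application of Lemma~\ref{lem:parallel}(a) completes the proof.
\end{proof}

\section{Factorization outside small sets}\label{sec:factor}

\subsection{Approximation by Lipschitz paths}

We begin with a linear statement. The Hamiltonian vector field of $H$ is $X_H:=J\nabla H$.

\begin{lem}\label{lem:linear}
Let $v\in C^1_c(2B,\R^d)$ with $|Dv|\le2\eps$, and let the skew-symmetric part of $JDv$ be bounded by $\Lambda\eps^2$. If $\eps$ is small in terms of $\Lambda$, there is $H\in C^\infty_c(4B)$ with
\[
\|D^2H\|_\infty\le C_0\eps,\qquad\|DX_H-Dv\|_{L^2}\le C(\Lambda)\eps^2.
\]
The constant $C_0$ depends only on $d$.
\end{lem}

\begin{proof}
After mollifying, we may assume that $v$ is smooth. Consider the Helmholtz decomposition $-Jv=\nabla G+\beta$. The field $\beta$ is a first derivative of the Newtonian potential of the curl of $-Jv$. Hence
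\[
\|D\beta\|_{L^2}+\|\beta\|_{L^2(3B)}\le C(\Lambda)\eps^2.
\]
On the connected shell $3B\setminus\overline{2B}$ we have $\nabla G=-\beta$. After subtracting a constant, $G$ has $W^{2,2}$-norm at most $C(\Lambda)\eps^2$ there. Cutting $G$ off in this shell, we get $H_0\in C_c^\infty(3B)$ with $D^2H_0=-JDv+E$ and $\|E\|_{L^2}\le C(\Lambda)\eps^2$.

The set $\Omega:=\{M|D^2H_0|>3\eps\}$ is contained in $\{M|E|>\eps\}$. So it has measure at most $C(\Lambda)\eps^2$ and lies in $\frac72B$. By Lemma~\ref{lem:reg}(c), $\|D^2H_0^\Omega\|_\infty\le C_0\eps$. Moreover,
\[
\|D^2H_0^\Omega-D^2H_0\|_{L^2}\le C\eps|\Omega|^{1/2}+\|E\|_{L^2}\le C(\Lambda)\eps^2.
\]
A mollification of $H_0^\Omega$ has the required properties.
\end{proof}

\begin{prop}\label{prop:path}
Let $\eps$ be small and $F\in\cS(B,\eps)$. Then $F=w\,b_1$, where $w\in\cS(4B,C\eps)$ satisfies $\|Dw-I\|_{L^2}\le C\eps^2$, and $(b_t)_{t\in[0,1]}$ is a path in $\cS(4B,C\eps)$ with $b_0=\id$ and $\|b_tb_s^{-1}\|\le C\eps|t-s|$.
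\end{prop}

\begin{proof}
Let $u:=F-\id$. Since $F$ is symplectic, $JDu$ is symmetric up to an error $C\eps^2$. For $b\in\cS(4B,2C_0\eps)$, the field $v:=u\circ b^{-1}$ satisfies $|Dv-Du\circ b^{-1}|\le C\eps^2$. We apply Lemma~\ref{lem:linear} to $v$. As $b$ preserves volume, we obtain $H$ with $\|D^2H\|_\infty\le C_0\eps$ and
\begin{equation}\label{eq:track}
\|DX_H\circ b-Du\|_{L^2}\le C\eps^2.
\end{equation}
For fixed $H$, the left hand side is uniformly continuous in $b$ with respect to the uniform distance. The set $\cS(4B,2C_0\eps)$ is totally bounded for this distance. After doubling $C$, we therefore find $\gamma>0$ such that for each $b$, a single $H$ satisfies \eqref{eq:track} for all maps within uniform distance $\gamma$ of $b$.

We subdivide $[0,1]$ so finely that our flows move points by less than $\gamma$ on each subinterval. On a subinterval with left endpoint $s$, we let $\partial_tb_t=X_H\circ b_t$ with the $H$ chosen for $b_s$. Then $\partial_tDb_t=(DX_H\circ b_t)Db_t$. Gronwall's lemma gives $\|b_t\|\le2C_0\eps$, so the construction can be continued, and it gives the Lipschitz estimate. By \eqref{eq:track}, $\|\partial_tDb_t-Du\|_{L^2}\le C\eps^2$. Integration yields $\|Db_1-DF\|_{L^2}\le C\eps^2$, and we set $w:=Fb_1^{-1}$.
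\end{proof}

\subsection{Pieces and their expansion}

Let $\theta\in(0,1)$, and let $\eps$ be small in terms of $\theta$. We use constants $\Lambda_0\le\dots\le\Lambda_{d+1}$ that depend only on $d$. The first is fixed in Section~\ref{sec:reduce}, and $\Lambda_{i+1}=C\Lambda_i$ with $C$ given by the next proof. We set
\[
\delta_{\ell,k}(x):=\max_{i<\ell}\dist(x,\Sigma_i(k)),\qquad\delta_{0,k}:=0.
\]
This function increases with $\ell$ and decreases with $k$.

\begin{defi}
Let $0\le\ell\le d$. A \emph{piece of level $\ell$} consists of a cube $Q\in\cD_\ell(k)$ and a map $F$ with $\|F\|\le\Lambda_\ell\eps$ such that
\begin{equation}\label{eq:level}
|D^2F|\le\Lambda_\ell\eps/\delta_{\ell,k+\ell}\quad\text{on }\operatorname{int}Q\cap\{\delta_{\ell,k+\ell}>0\},
\end{equation}
in the sense of distributions. The \emph{map of the piece} is $p:=F_Q$, see \eqref{eq:piece}. If $\ell=0$ and $F$ is supported in $Q$, we also allow $p:=F$, and then speak of an \emph{initial} piece. We let $B_Q$ be the ball of radius $10\operatorname{diam}Q$ around the centre of $Q$.
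\end{defi}

In both cases $p=\hat F^{-1}F$, where $\hat F$ is $F^Q$ or $\id$. We have $\|\hat F\|\le C\Lambda_\ell\eps$ and
\begin{equation}\label{eq:hat}
|D^2\hat F|\le\frac{C\Lambda_\ell\eps}{\max\{\dist(\cdot,\partial Q),\delta_{\ell,k+\ell}\}}\quad\text{on }\operatorname{int}Q.
\end{equation}
Indeed, in \eqref{eq:reg} we bound the oscillation by $2\|F\|$ if the first entry of the maximum is the larger one, and by \eqref{eq:level} otherwise.

\begin{prop}\label{prop:expand}
The map $p$ of a piece with cube $Q$ is a product of
\begin{itemize}
\item at most $C/\theta$ elements of $\cS(B_Q,\theta\eps)$, and
\item at most $C$ maps, each of which is the product of the maps of a finite family of pieces, called the \emph{children}.
\end{itemize}
Within each family, the balls $KB_{Q'}$ are disjoint, lie in $B_Q$ and have total volume at most $C\eps^2\theta^{-2}|Q|$. If we expand the children in the same way and iterate, the process ends after finitely many steps.
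\end{prop}

\begin{proof}
\emph{Step 1.} We apply Proposition~\ref{prop:path} to $p$, after rescaling, and get $p=w\,b_1$. Subdividing the path, we write $b_1=g_1\cdots g_N$ with $N\le C/\theta$. We truncate the generating function of $w$ by Lemma~\ref{lem:reg}(c) at the height $\theta\eps/C$, and call the resulting map $g_0$. In this way we obtain an open set $U\subseteq B_Q$ with $|U|\le C\eps^2\theta^{-2}|Q|$ such that
\[
p=g_0g_1\cdots g_N\text{ outside }U,\qquad\|g_i\|\le\theta\eps/C,\qquad\sum\|g_i\|\le C\Lambda_\ell\eps.
\]
Let $U_i:=g_{i+1}\cdots g_N(U)$ and $g:=g_0^{U_0}\cdots g_N^{U_N}$. By Corollary~\ref{cor:reg}, the factors of $g$ lie in $\cS(B_Q,\theta\eps)$, and $g=p$ outside $U$. The partial products are uniformly bi-Lipschitz, so the chain rule gives
\begin{equation}\label{eq:g}
\|g\|\le C\Lambda_\ell\eps,\qquad|D^2g|\le C\Lambda_\ell\eps/\dist(\cdot,U^c)\ \text{ on }U.
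\end{equation}

\emph{Step 2.} Write $\cW_i:=\cW_i(U)$. Since $|U|$ is small, these cubes are smaller than $Q$. In particular, a cube of $\cW_\ell$ either lies in $Q$ or misses its interior. We define maps $L_{\ell+1},\dots,L_{d+1}$ by
\begin{equation}\label{eq:cut}
g^{-1}p=L_{\ell+1}\prod_{Q'\in\cW_\ell,\ Q'\subseteq Q}F_{Q'},\qquad L_i=L_{i+1}\prod_{Q'\in\cW_i}(L_i)_{Q'}\quad(\ell<i\le d).
\end{equation}
The products converge, because the norms of their factors tend to $0$ by uniform continuity. Each $L_i$ is the identity outside $U$. Note that the first product is formed from $F$ and not from $p$; this prevents the constants from growing.

For $x\in U$, let $k(x)$ be the largest generation of a cube of any $\cW_j$ that contains $x$. Every such cube has generation $k(x)$ or $k(x)-1$. We claim that
\begin{equation}\label{eq:claim}
\|L_i\|\le\Lambda_i\eps,\qquad|D^2L_i(x)|\le\frac{\Lambda_i\eps}{\delta_{i,\,k(x)+i-1}(x)}
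\end{equation}
for $x$ in the interiors of the cubes of $\cW_{i-1}$, where $L_i$ is smooth. The bounds on the norms are clear.

Let $i=\ell+1$. On a cube $Q'\in\cW_\ell$ outside $Q$ we have $L_{\ell+1}=g^{-1}$, and on a cube $Q'\subseteq Q$ we have
\[
L_{\ell+1}=g^{-1}\hat F^{-1}F^{Q'}.
\]
We estimate the three factors in the latter case; the former case only needs the last estimate.
\begin{itemize}
\item The pair $(Q',F)$ is a piece of level $\ell$, so \eqref{eq:hat} applies to $F^{Q'}$ at $x$.
\item For $\hat F$ we need \eqref{eq:hat} at $x':=\hat F^{-1}F^{Q'}(x)=pF_{Q'}^{-1}(x)$. The map $pF_{Q'}^{-1}$ fixes $\partial Q$, so $|x'-x|\le C\eps\dist(x,\partial Q)$. The denominator in \eqref{eq:hat} is $1$-Lipschitz, and hence has comparable values at $x$ and $x'$.
\item For $g$ we need \eqref{eq:g} at $L_{\ell+1}(x)$. The distance of this point from $U^c$ is comparable to $\dist(x,U^c)$, which is at least $q^{-k(x)}$.
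\end{itemize}
The faces of $Q$ and $Q'$ lie in $\Sigma_\ell(k(x)+\ell)$. So all three denominators are at least $\delta_{\ell+1,k(x)+\ell}(x)/C$, and \eqref{eq:claim} follows.

Now assume \eqref{eq:claim} for some $i\le d$, and let $Q'\in\cW_i$ have generation $k'$. On $Q'$ we have $k(x)+i-1\le k'+i$. Since $DL_i$ is continuous across the faces of the cubes of $\cW_{i-1}$, condition \eqref{eq:level} holds, and $(Q',L_i)$ is a piece of level $i$. On $Q'$ we have $L_{i+1}=L_i^{Q'}$. Thus \eqref{eq:hat} and $k'\le k(x)$ give \eqref{eq:claim} for $i+1$.

\emph{Step 3.} By \eqref{eq:grids} and \eqref{eq:claim}, the map $L:=L_{d+1}$ satisfies $|D^2L|\le C\eps/\dist(\cdot,U^c)$ on $U$. It is the identity outside $U$. So its generating function $S$ has $\nabla S=0$ outside $U$, and
\[
|\nabla S|\le C\eps\dist(\cdot,U^c),\qquad|D^3S|\le C\eps/\dist(\cdot,U^c)\quad\text{on }U.
\]
The point $\mu_{tS}(x)$ moves with speed at most $C|\nabla S(\mu_{tS}(x))|$, and is constant for $x\notin U$. By \eqref{eq:cayley}, the function $t\mapsto Df_{tS}(x)$ is therefore $C\eps$-Lipschitz. Hence $L$ is a product of $C/\theta$ elements of $\cS(B_Q,\theta\eps)$.

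\emph{Step 4.} All factors of the products in \eqref{eq:cut} are maps of pieces. In each product, we combine the factors of norm at most $\theta\eps$ into one element of $\cS(B_Q,\theta\eps)$. The finitely many other factors are the children. We divide them into families according to their level and colour. The assertions about the balls follow from the choice of the Whitney cubes and the bound on $|U|$.

Finally, consider a chain of successive children. The level does not decrease along it, so it changes at most $d$ times. While it is constant, $F$ stays the same and the cubes shrink. Hence $\|F_{Q'}\|\le C\osc(DF;Q')$ drops below $\theta\eps$ after finitely many steps. So all chains are finite, and K\"onig's lemma gives the last assertion.
\end{proof}

\section{Reduction of the norm}\label{sec:reduce}

\begin{prop}\label{prop:reduce}
There are constants $\eps_0,R,m$ and $C_2,C_3,\dots$, depending only on $d$, with the following property. For $\eps\le\eps_0$ and $f\in\cS(B,\eps)$ there are $f'\in\cS(\frac12B,\frac12\eps)$ and $S'\in C^\infty_c(RB)$ such that $\|D^kS'\|_\infty\le C_k\eps$ for $k\ge2$ and
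\[
\sym f\approx\sym{f_{S'}}+\sym{f'}\quad\text{in }RB,\text{ at size $\eps$ and with cost }m.
\]
\end{prop}

\begin{proof}
We choose a small $\theta$, then a large integer $N$ and a small $\gamma$, and finally $\eps_0$. The constants $C$ do not depend on these choices. The costs may depend on $\theta$, $N$ and $\gamma$, but not on $f$ or $\eps$.

\emph{Step 1: Averaging.} By Proposition~\ref{prop:path}, $f=w\,g_N\cdots g_1$ with $g_i\in\cS(4B,C\eps/N)$. Let $t_1,\dots,t_N$ be independent random vectors with a fixed smooth density $\varphi$ supported in $B$. Let $\tau_i$ be the translation by $t_i$, and put
\[
h_i:=(\tau_ig_i\tau_i^{-1})\cdots(\tau_1g_1\tau_1^{-1}),\qquad h:=w\,h_N.
\]
Then $h\in\cS(5B,C\eps)$, and $f\approx h$ by Lemma~\ref{lem:conj}(a). With $A_i:=Dg_i-I$, the chain rule gives
\[
Dh_N(x)=I+\sum_iA_i\bigl(h_{i-1}(x)-t_i\bigr)+O(\eps^2).
\]
Given $t_1,\dots,t_{i-1}$, the $i$-th summand has the expectation
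\[
(A_i*\varphi)(h_{i-1}(x))=(A_i*\varphi)(x)+O(\eps^2/N).
\]
The differences between the summands and their conditional expectations are orthogonal and bounded by $C\eps/N$. Let $A:=\sum_iA_i*\varphi$, which is a $C\eps$-Lipschitz function. Integrating over $x$ and using the $L^2$-bound for $w$, we find a choice of the $t_i$ with
\[
\|Dh-I-A\|_{L^2}\le C\eps\,(N^{-1/2}+\eps).
\]

\emph{Step 2: The initial pieces.} Let $h=f_S$. By \eqref{eq:cayley} and the Lipschitz bound for $A$, the last estimate also holds for $JD^2S-A$. Let $S'$ be the mollification of $S$ at scale $\gamma$. Then $\|D^kS'\|_\infty\le C(k,\gamma)\eps$, and $T:=S-S'$ satisfies
\[
\|D^2T\|_\infty\le C\eps,\qquad\|D^2T\|_{L^2}\le C\sigma\eps,\qquad\text{where }\sigma:=N^{-1/2}+\gamma+\eps.
\]
We apply Lemma~\ref{lem:reg} to $T$ and $\Omega:=\{M|D^2T|>\theta\eps\}$. This set has measure at most $C\sigma^2\theta^{-2}$. Put $S_0:=S'+T^\Omega$ and $g:=f_{S'}^{-1}f_{S_0}$. Since $|D^3S'|\le C\eps/\gamma$, formula \eqref{eq:cayley} gives
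\[
\|g\|\le C\theta\eps+C\eps^2/\gamma\le C\theta\eps.
\]
We add the functions $T_Q$ to $S_0$, one colour at a time, and obtain $S_0,S_1,\dots,S_e=S$ with $e\le C$. Thus
\[
h=f_{S'}\cdot g\cdot(f_{S_0}^{-1}f_{S_1})\cdots(f_{S_{e-1}}^{-1}f_{S_e}).
\]
The map $f_{S_{j-1}}^{-1}f_{S_j}$ is the identity outside the separated sets $\mu_{S_j}^{-1}(2Q)$, where $Q$ has colour $j$. So it is a product of maps supported in these sets. Their norms are at most $\Lambda_0\eps$ for a constant $\Lambda_0=\Lambda_0(d)$, and tend to $0$ by uniform continuity.

In each colour, we combine the maps of norm at most $\theta\eps$ into one. Each of the finitely many others becomes an initial piece after a translation and a dilation, and we use these coordinates for all its descendants. We have shown that
\begin{equation}\label{eq:root}
\sym f\approx\sym{f_{S'}}+\sym{g'}+\sum_{j\le e}\sym{v_j}.
\end{equation}
Here $g'\in\cS(8B,C\theta\eps)$, and each $v_j$ is a finite product of initial pieces whose balls $KB_Q$ are disjoint, lie in $8B$ and have total volume at most $C\sigma^2\theta^{-2}$.

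\emph{Step 3: Removing the pieces.} We first describe one stage at unit scale. Let $u$ be a finite product of translated pieces whose balls $B_Q$ are disjoint and lie in $B$. By Proposition~\ref{prop:expand} and Lemma~\ref{lem:parallel}(a), $\sym u$ is equivalent to a sum of two kinds of terms.
\begin{itemize}
\item There are at most $C/\theta$ elements of $\cS(B,\theta\eps)$. We translate them into disjoint balls, and call their product $o$. Then $\|o\|\le\theta\eps$.
\item There are at most $C$ products of children. In each, the balls $KB_{Q'}$ are disjoint and have total volume at most $C\eps^2\theta^{-2}$. For small $\eps$, Proposition~\ref{prop:conc} and Lemma~\ref{lem:conj}(a) move these families into disjoint balls within $\frac12B$. We call their product $u'$.
\end{itemize}
Hence $\sym u\approx\sym o+\sym{u'}$ in $R_1B$, where $R_1\ge2$ and the cost depend only on $d$ and $\theta$. The map $u'$ is again a product of translated pieces with disjoint balls $B_{Q'}$.

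Now let $\rho_i:=2^{-i}/(20R_1)$, $z_i:=10R_1\rho_ie_1$ and $Z_i:=B(z_i,\rho_i)$ for $i\ge1$. Let $W_i$ be the $R_1\rho_i$-neighbourhood of the segment $[z_{i+1},z_i]$. Then $W_i\subseteq B$, and $W_i\cap W_{i'}=\emptyset$ for $|i-i'|\ge2$.

We choose $N$, $\gamma$ and $\eps_0$ so that $\sigma$ is small enough to apply Proposition~\ref{prop:conc} to the $v_j$ and to move them into disjoint balls within $Z_1$. This gives $\sum_j\sym{v_j}\approx\sym{u_1}$, with $u_1$ supported in $Z_1$. Inductively, we carry out the stage described above in $Z_i$ and translate the new pieces to $Z_{i+1}$. We obtain
\[
\sym{u_i}\approx\sym{o_i}+\sym{u_{i+1}}\quad\text{in }W_i,
\]
with a cost independent of $i$. The maps $o_i$ have disjoint supports, and by Proposition~\ref{prop:expand}, $u_i=\id$ for large $i$.

We apply Lemma~\ref{lem:parallel}(a) once to the even and once to the odd indices, and add the results. The terms $u_2,u_3,\dots$ cancel. Hence $u_1\approx\prod_io_i$, with a cost that does not depend on the number of stages. Together with \eqref{eq:root}, this gives
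\[
\sym f\approx\sym{f_{S'}}+\sym{f''},\qquad f'':=g'\prod_io_i\in\cS(8B,C\theta\eps).
\]

\emph{Step 4: Shrinking the support.} We multiply the generating function of $f''$ by the partial sums of a fixed partition of unity, and take the quotients of consecutive maps. This writes $f''$ as a product of $C$ maps of norm at most $C\theta\eps$, each supported in a ball of radius $\frac12$. We translate them into $\frac12B$ and call their product $f'$. Then $f''\approx f'$ and $\|f'\|\le C\theta\eps$. The last constant does not depend on $\theta$, so $\|f'\|\le\eps/2$ for small $\theta$.
\end{proof}

\section{Conclusion}

\subsection{The local result}

We write $\Ham^\infty_c(U)$ for the group of compactly supported smooth Hamiltonian diffeomorphisms of $U$.

\begin{thm}\label{thm:local}
There are $\eps_0>0$ and $R'$, depending only on $d$, such that
\[
\cS(B,\eps_0)\subseteq[\cG(R'B),\cG(R'B)]\cdot\Ham^\infty_c(R'B).
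\]
\end{thm}

\begin{proof}
Let $r_j:=9/(j+3)^2$ for $j\ge0$. Then $r_0=1$, $r_{j+1}\ge r_j/2$ and $\sum r_j<\infty$. With $R\ge1$ from Proposition~\ref{prop:reduce}, we put $z_0:=0$ and $z_{j+1}:=z_j+10Rr_je_1$. Let $W_j$ be the $2Rr_j$-neighbourhood of $[z_j,z_{j+1}]$. These sets are disjoint for indices that differ by at least $2$, and their union is relatively compact in a ball $R'B$.

Let $f_0\in\cS(B,\eps_0)$. Given $f_j\in\cS(B(z_j,r_j),2^{-j}\eps_0)$, we apply Proposition~\ref{prop:reduce} after rescaling, and translate the resulting map $f'$ to $z_{j+1}$. This gives $f_{j+1}\in\cS(B(z_{j+1},r_{j+1}),2^{-j-1}\eps_0)$ and
\[
\sym{f_j}\approx\sym{f_{S_j}}+\sym{f_{j+1}}\quad\text{in }W_j,\text{ at size }2^{-j}\eps_0,
\]
with a cost independent of $j$. The functions $S_j$ are supported in the disjoint balls $B(z_j,Rr_j)$, and $\|D^kS_j\|_\infty\le C_k2^{-j}\eps_0r_j^{2-k}$. As $r_j$ decays only polynomially, $S:=\sum S_j$ is smooth. Hence $\prod f_{S_j}=f_S$ belongs to $\Ham^\infty_c(R'B)$.

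We apply Lemma~\ref{lem:parallel}(b) to the even and to the odd indices. The maps $f_1,f_2,\dots$ cancel, so $f_0$ and $f_S$ have the same class in the abelianization of $\cG(R'B)$.
\end{proof}

\subsection{Proofs of the main theorems}\label{sec:global}

The remaining arguments follow the pattern of the smooth case (cf.\ \cite{Ba}). We use Banyaga's theorem in the following form: the group $\Ham^\infty(M)$ is simple for closed connected $M$, and the kernel of $\Cal$ in $\Ham^\infty_c(U)$ is simple.

\begin{proof}[Proof of Theorem A]
Let $N\ne\{\id\}$ be a normal subgroup of $\Ham^1(M)$. Some $t\in N$ displaces a Darboux ball $B_0$ from itself. For $a,b\in\cG(B_0)$ we have $[a,b]=[[a,t],b]\in N$. In particular, $N$ contains non-trivial smooth Hamiltonian diffeomorphisms. By Banyaga's theorem, $\Ham^\infty(M)\subseteq N$.

Each point has a neighbourhood which is moved into $B_0$ by an element of $\Ham^\infty(M)$. So we can cover $M$ by finitely many Darboux balls $B_i$ whose $R'$-fold enlargements $B_i'$ are Darboux balls with $[\cG(B_i'),\cG(B_i')]\subseteq N$. By Theorem~\ref{thm:local}, $N$ contains all maps of norm at most $\eps_0$ that are supported in some $B_i$. We call these maps \emph{local}. The group $N$ also contains their conjugates by smooth symplectically isotopic-to-the-identity maps $\psi$, because on $B_i$ such a map $\psi$ agrees with a smooth Hamiltonian diffeomorphism.

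A Weinstein chart (see \cite{MS}) identifies a neighbourhood of $\id$ in $\Symp^1(M)$ with a convex neighbourhood of $0$ in the space of closed $1$-forms of class $C^1$. We write $\phi_\alpha$ for the map that belongs to $\alpha$. Decompose $\alpha=\beta+dS$, where $\beta$ is harmonic and $S$ is of class $C^2$ with mean zero. Let $(\chi_i)$ be a partition of unity with supports in the $B_i$, and set $\alpha_i:=\beta+d((\chi_1+\dots+\chi_i)S)$. If $\alpha$ is small, then each $\phi_{\alpha_{i-1}}^{-1}\phi_{\alpha_i}$ is local. So $\phi_\alpha$ is the product of the smooth map $\phi_\beta$ and local maps.

Replacing $\alpha$ by $t\alpha$, we see that the same factorization holds in the universal covering group. The paths of the local factors are supported in balls, and hence have zero flux. Now let $f\in\Ham^1(M)$. We subdivide a path of zero flux from $\id$ to $f$ and factorize each step. Collecting the smooth factors, we get $f=sh$. Here $h$ is a product of conjugates of local maps as above, and $s$ is the endpoint of a smooth symplectic isotopy. As flux is additive, this isotopy has zero flux, so $s\in\Ham^\infty(M)$. Thus $f\in N$.
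\end{proof}

\begin{proof}[Proof of Theorem B]
Let $N\ne\{\id\}$ be a normal subgroup of $\ker\Cal$. Given two elements of $\cG(U)$, there are smooth maps with any prescribed Calabi invariant whose supports are disjoint from theirs. Hence conjugation of an element of $N$ by a member of $\cG(U)$ can be realized within $\ker\Cal$. So $N$ is normal in $\cG(U)$.

As in the previous proof, $N$ contains $[\cG(B'),\cG(B')]$ for all sufficiently small balls $B'$ around any given point. By Banyaga's theorem, it contains the kernel of $\Cal$ in $\Ham^\infty_c(U)$. We subdivide a path and apply a partition of unity to the generating functions of the steps. This shows that $\cG(U)$ is generated by maps to which Theorem~\ref{thm:local} applies inside such balls $B'$. Therefore $\cG(U)=N\cdot\Ham^\infty_c(U)$, and we conclude that $N=\ker\Cal$.

The commutator subgroup of $\cG(U)$ is a non-trivial normal subgroup of $\ker\Cal$, so the two coincide.
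\end{proof}

\end{document}
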